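\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\DeclareMathOperator{\IN}{IN}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\df}{def}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{repA}{Theorem \ref{thm:main}}
\newtheorem*{repB}{Corollary \ref{cor:twoSided}}
\newtheorem*{repC}{Theorem \ref{thm:flags}}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\title{The Topological Overlap of a Matroid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

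\begin{abstract}
We show that for every matroid of rank $r$ and every continuous map from its
independence complex to $\R^{r-1}$, some point is covered by at least a
$27^{-r}$ fraction of the bases. No symmetry or realizability is assumed, and
the same bound holds for valuated matroids. The exponential order is best
possible: once its elements are replaced by large parallel classes, every
matroid has overlap within a factor $10^{r}$ of $r!/r^{r}$. The proof uses
optimal bases for random costs to map the complement of a tropical linear space
to the independence complex, and then applies Gromov's convex partition theorem.
Finally, we deduce a bound for the order complex of any geometric lattice which
is also optimal up to an exponential factor.
\end{abstract}

\maketitle

\section{Introduction}

The \textit{topological overlap} of a pure $d$-dimensional simplicial complex is
the largest $c$ such that, under every continuous map to $\R^{d}$, some point
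lies in the images of at least a $c$ fraction of the facets. The model case is
the $d$-skeleton of a large simplex. Here Boros--F\"uredi \cite{BF} and
B\'ar\'any \cite{barany} proved that affine maps have overlap bounded below in
terms of $d$ alone. Gromov \cite{gromov10} extended this to continuous maps,
with asymptotic constant $2d/((d+1)(d+1)!)$. In the other direction, Bukh,
Matou\v{s}ek, and Nivasch \cite{BMN} constructed affine maps with asymptotic
overlap at most $(d+1)!/(d+1)^{d+1}$. The gap between factorial and exponential
decay was closed only recently, when Norin \cite{norin} found the sharp
asymptotic constant. We quote this from \cite[\S7]{tverberg}, where a weaker
bound is derived by counting Tverberg partitions.

The $d$-skeleton of a simplex is the independence complex of a uniform matroid
of rank $r=d+1$, and the same problem has been studied for other matroids.
Gromov \cite{gromov10} bounded the overlap of partition matroids. For affine
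maps this case is the \textit{colorful selection lemma}, and the best published
constants we know are the factorial ones of Karasev \cite{karasev} and Jiang
\cite{jiang}. Lubotzky, Meshulam, and Mozes \cite{LMM} treated all matroids
whose automorphism group is transitive on bases, and they asked for improvements
to their bounds. These arguments contract cochains one dimension at a time,
which costs a factor of roughly $r!$. Matou\v{s}ek and Wagner \cite{MW} showed
that better expansion estimates alone cannot remove this loss, even for the
simplex. In this paper we prove that the overlap of \textit{every} matroid is at
worst exponentially small in its rank.

Our argument makes no use of cochains. A vector of costs $x\in\R_{>0}^{n}$
singles out the elements which lie in every cheapest basis of a matroid $M$.
These form an independent set, which is non-empty when $x$ avoids a certain
union $T$ of linear subspaces of codimension $r$. We obtain a continuous map
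\begin{equation}\label{eq:introMap}
  g\colon \R_{>0}^{n}\setminus T\longrightarrow |\IN(M)|
\end{equation}
to the independence complex. A fiber of a map to $\R^{r-1}$ typically has
codimension $r-1$, so $T$ is just small enough to be neglected. Composing with
$g$ therefore turns a question about $M$ into a question about a log-concave
measure on an orthant. There we can use the localization method from Gromov's
proof of the waist inequality \cite{gromov03}.

\subsection{Main results}
We allow the bases to be weighted by a \textit{valuation} $w$ in the sense of
Dress and Wenzel (Definition \ref{def:valuation}), and we write $\ov(M,w)$ for
the overlap of $\IN(M)$ with these weights. The valuation $w\equiv1$ gives the
unweighted overlap.

\begin{repA}
Let $M$ be a matroid of rank $r\geq2$, and let $w$ be a valuation on $M$. Then,
\[
  \ov(M,w)\;\geq\;\frac{3}{(6\sqrt e)^{r}}\cdot\frac{r!}{r^{r}}\;>\;27^{-r}.
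\]
\end{repA}

The order of this bound cannot be improved for any matroid once parallel
elements are allowed. Let $(M^{(m)},w^{(m)})$ be obtained from $(M,w)$ by
replacing each element with $m$ parallel copies.

\begin{repB}
Let $M$ be a matroid of rank $r\geq2$, and let $w$ be a valuation on $M$. Then,
\[
  10^{-r}\cdot\frac{r!}{r^{r}}\;\leq\;\ov\bigl(M^{(m)},w^{(m)}\bigr)\;\leq\;
  \frac{r!}{r^{r}}+O_{r}(1/m).
\]
In particular, the infimum of the overlaps of all matroids of rank $r$ is
$e^{-\Theta(r)}$.
\end{repB}

We do not determine the optimal base of the exponential. For uniform matroids
our constant is weaker than Norin's; the content of Theorem \ref{thm:main} is
that one exponential bound serves for all matroids, realizable or not.

A second complex attached to a matroid is the order complex $\Delta(M)$ of the
proper part of its lattice of flats. Its expansion has been studied for
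projective geometries \cite{gromov10,LMM} and for homogeneous geometric lattices
\cite{DD}. We weight each flag of flats by the number of independent sequences
which generate it. For a projective geometry these weights are constant.

\begin{repC}
Let $M$ be a matroid of rank $r+1\geq3$. Then, $\ov(\Delta(M))\geq 27^{-r}/r!$.
On the other hand, $\ov(\Delta(U_{r+1,m}))\leq 1/r!+O_{r}(1/m)$.
\end{repC}

\subsection{Outline}
Section \ref{section:background} collects what we need about valuated matroids
and convex partitions. In Section \ref{section:overlap} we define the overlap of
a matroid, give examples, and prove the upper bound in Corollary
\ref{cor:twoSided}.

The proof of Theorem \ref{thm:main} occupies Sections
\ref{section:costs}--\ref{section:lower}. In Section \ref{section:costs} we show
that the probability that a given basis is optimal, or nearly optimal, for
random costs exceeds its normalized weight by at most an exponential factor. In
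Section \ref{section:margins} we construct the map \eqref{eq:introMap}. In
Section \ref{section:lower} we cut the space of costs into thin convex pieces
whose barycenters lie in one fiber, and we add up the contributions of the
pieces. Section \ref{section:flags} treats lattices of flats. The two facts
about log-concave measures that we use are proved in Appendix
\ref{section:pancakes}.

\section{Background and notation}\label{section:background}

In this section we fix our conventions for matroids and valuations, and we state
the topological input to the proof.

\subsection{Matroids}
Our reference for matroids is \cite{oxley}. Unless we say otherwise, $M$ is a
matroid of rank $r\geq2$ on $[n]=\{1,\dots,n\}$, and $d:=r-1$. Loops and
parallel elements are allowed. We write $\cB(M)$ for the set of bases, $\cl$ for
the closure operator, and $U_{r,n}$ for the uniform matroid. The
\textbf{independence complex} $\IN(M)$ is the $d$-dimensional simplicial complex
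of independent sets. Its geometric realization $|\IN(M)|$ is the union of the
closed simplices
\[
  |B|:=\Bigl\{v\in\R^{n}_{\geq0}:\textstyle\sum_{i}v_{i}=1
  \text{ and }v_{i}=0\text{ for }i\notin B\Bigr\},\qquad B\in\cB(M).
\]
We abbreviate $(B\setminus\{b\})\cup\{j\}$ to $B-b+j$ and $\prod_{b\in B}x_{b}$
to $x^{B}$.

\subsection{Valuated matroids}
We write the valuations of Dress and Wenzel \cite{DW} multiplicatively.

\begin{definition}\label{def:valuation}
A \textbf{valuation} on $M$ is a function $w\colon\cB(M)\to\R_{>0}$, extended by
zero to all other sets, with the following property. For all $B,B'\in\cB(M)$ and
$b\in B\setminus B'$, there is $j\in B'\setminus B$ such that
\begin{equation}\label{eq:exchange}
  w(B)\,w(B')\leq w(B-b+j)\,w(B'-j+b).
\end{equation}
The associated probability measure on $\cB(M)$ is
$\pi(B):=w(B)/\sum_{B'}w(B')$.
\end{definition}

\begin{example}
The function $w\equiv1$ is a valuation by symmetric basis exchange
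\cite{brualdi}. So is $w(B)=\lambda^{B}$ for any $\lambda\in\R^{n}_{>0}$. If $M$
is realized by a matrix over a field with a non-archimedean absolute value, then
the absolute values of the maximal minors form a valuation.
\end{example}

Fix a basis $B$. For $b\in B$ and $j\in[n]$, define the \textbf{exchange ratio}
\[
  a_{j,b}=a^{B}_{j,b}:=
  \begin{cases}
    w(B-b+j)/w(B) & j\notin B,\\
    1 & j=b,\\
    0 & j\in B\setminus\{b\}.
  \end{cases}
\]
These ratios control the weight of every other basis. This is Murota's
upper-bound lemma \cite{murota}, and we include its short proof.

\begin{lem}\label{lem:matching}
For all $B,B'\in\cB(M)$, there is a bijection $\alpha\colon B\to B'$ which fixes
$B\cap B'$ pointwise and satisfies
\[
  w(B')\leq w(B)\prod_{b\in B}a^{B}_{\alpha(b),b}.
\]
\end{lem}

\begin{proof}
We use induction on the size of $B\setminus B'$. If $B=B'$, take the identity.
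Otherwise, choose $b\in B\setminus B'$, and let $j$ be as in
\eqref{eq:exchange}. Then, $B'':=B'-j+b$ is a basis closer to $B$, and
$w(B')\leq a_{j,b}\,w(B'')$. The bijection for $B''$ fixes $b$. Changing its
value at $b$ to $j$ gives the bijection for $B'$.
\end{proof}

\subsection{Convex partitions}
A convex subset of $\R^{n}$ is a \textbf{$(d,\delta)$-pancake} if it lies within
Euclidean distance $\delta$ of a $d$-dimensional affine subspace. For $u$ in the
unit sphere $S^{n}\subseteq\R^{n+1}$, let
\[
  H(u):=\Bigl\{x\in\R^{n}:u_{n+1}+\textstyle\sum_{i=1}^{n}u_{i}x_{i}\geq0\Bigr\}.
\]
Given great subspheres $S_{1},\dots,S_{N}\subseteq S^{n}$, let $\mathcal K$ be
the family of sets $H(u_{1})\cap\dots\cap H(u_{N})$ with $u_{k}\in S_{k}$. A
function on $\mathcal K$ is \textbf{continuous} if it depends continuously on
$(u_{1},\dots,u_{N})$. We use Gromov's convex partition theorem \cite{gromov03}
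in the form proved by Klartag.

\begin{thm}[{\cite[Theorem 3.1 and Proposition 3.2]{klartag}}]\label{thm:partition}
Let $1\leq d\leq n-1$, let $\delta>0$, and let $\Omega\subseteq\R^{n}$ be a
closed ball centered at the origin. There exist $N\geq1$ and $d$-dimensional
great subspheres $S_{1},\dots,S_{N}$ with the following properties.
\begin{enumerate}
\item If the interior of $Q\in\mathcal K$ meets $\Omega$, then $Q\cap\Omega$ is
a $(d,\delta)$-pancake.
\item For every continuous $I\colon\mathcal K\to\R^{d}$, there are
$Q_{1},\dots,Q_{2^{N}}\in\mathcal K$ which partition $\R^{n}$ up to Lebesgue
measure zero and satisfy $I(Q_{1})=\dots=I(Q_{2^{N}})$.
\end{enumerate}
\end{thm}

Throughout, $\mu$ is the probability measure on $\R^{n}_{>0}$ with density
$e^{-(x_{1}+\dots+x_{n})}$. For a convex body $P\subseteq\R^{n}_{>0}$, we write
$\mu_{P}$ for $\mu$ conditioned on $P$, and $c(P):=\int x\,d\mu_{P}(x)\in P$ for
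its \textbf{barycenter}.

\section{The topological overlap of a matroid}\label{section:overlap}

In this section we define the invariant that we study, and we bound it from
above for matroids with large parallel classes.

\begin{definition}
For a continuous map $f\colon|\IN(M)|\to\R^{d}$ and a point $y\in\R^{d}$, let
\[
  \cB_{f}(y):=\{B\in\cB(M):y\in f(|B|)\}.
\]
The \textbf{topological overlap} of $(M,w)$ is
\[
  \ov(M,w):=\min_{f}\max_{y}\pi\bigl(\cB_{f}(y)\bigr).
\]
The extrema exist because $\pi$ takes finitely many values. We omit $w$ when
$w\equiv1$.
\end{definition}

\begin{example}\label{ex:affine}
Points $p_{1},\dots,p_{n}\in\R^{d}$ define the affine map
$f(v)=\sum_{i}v_{i}p_{i}$, and $\cB_{f}(y)$ consists of the bases with
$y\in\conv\{p_{b}:b\in B\}$. If $M$ is a direct sum of $r$ matroids of rank one,
then the points are divided into $r$ colors and we are counting colorful
simplices. If $M$ is graphic, then the points label the edges of a connected
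graph on $r+1$ vertices and we are counting spanning trees.
\end{example}

\begin{example}
The complex $\IN(U_{2,3})$ is the boundary of a triangle. Under any continuous
map to $\R$, its three edges are sent to pairwise intersecting intervals, which
have a common point. Therefore, $\ov(U_{2,3})=1$.
\end{example}

The large overlap in the last example disappears when we add parallel elements.
Let $M^{(m)}$ be the matroid on $[n]\times[m]$ whose bases are the sets
$\{(b,k_{b}):b\in B\}$ with $B\in\cB(M)$ and $k_{b}\in[m]$, and let $w^{(m)}$
assign the weight $w(B)$ to such a set. This is again a valuation. Indeed, to
verify \eqref{eq:exchange} we swap two copies of the same element when possible,
and otherwise we apply \eqref{eq:exchange} for $w$.

\begin{prop}\label{prop:parallel}
For every valuation $w$ on $M$,
$\ov(M^{(m)},w^{(m)})\leq r!/r^{r}+O_{r}(1/m)$.
\end{prop}

\begin{proof}
By \cite{BMN}, there are $p_{1},\dots,p_{m}\in\R^{d}$ such that no point lies in
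more than $(m/r)^{r}+O_{r}(m^{d})$ of the $d$-simplices that they span. (For
$d=1$, any $m$ distinct points will do.) Take the affine map which sends $(i,k)$
to $p_{k}$. In a random basis of $M^{(m)}$, the indices $k_{b}$ are independent
and uniform. They are distinct with probability $1-O_{r}(1/m)$, and in that case
they form a uniformly random $r$-element subset of $[m]$. Dividing by
$\binom{m}{r}$ gives the bound.
\end{proof}

\section{Weights of bases via random costs}\label{section:costs}

In this section we introduce a second probability measure on $\cB(M)$, which
comes from the measure $\mu$ on the orthant, and we compare it with $\pi$. We
then show that it is stable under rescaling the costs by bounded factors.

\subsection{Optimal bases}

\begin{definition}
A basis $B$ is \textbf{optimal} at $x\in\R^{n}_{>0}$ if it maximizes
$w(B)/x^{B}$. We set
\[
  \gamma(B):=\mu\{x:B\text{ is optimal at }x\}.
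\]
\end{definition}

The optimal basis is unique for almost every $x$, so $\gamma$ is a probability
measure. When $w\equiv1$, it is the familiar distribution of the basis chosen by
the greedy algorithm from a uniformly random ordering of $[n]$.

\begin{example}
Let $M$ be the loopless matroid of rank $2$ on $[4]$ whose only parallel pair is
$\{1,2\}$, and let $w\equiv1$. Each of the five bases has $\pi(B)=1/5$, while
$\gamma(\{3,4\})=1/6$ and the other four bases have $\gamma(B)=5/24$.
\end{example}

As is well known \cite{DW}, optimality can be tested by single exchanges.

\begin{lem}\label{lem:optimal}
A basis $B$ is optimal at $x$ if and only if $x_{j}\geq a_{j,b}\,x_{b}$ for all
$b\in B$ and $j\in[n]$.
\end{lem}

\begin{proof}
The inequalities with $j\in B$ always hold. For $j\notin B$, replacing $b$ by
$j$ multiplies $w(B)/x^{B}$ by $a_{j,b}x_{b}/x_{j}$, so the inequalities are
necessary. If they hold, then Lemma \ref{lem:matching} gives
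\[
  \frac{w(B')}{x^{B'}}\leq w(B)\prod_{b\in B}\frac{a_{\alpha(b),b}}{x_{\alpha(b)}}
  \leq\frac{w(B)}{x^{B}}
\]
for every basis $B'$.
\end{proof}

The next result is the comparison between $\gamma$ and $\pi$. The tangent
hyperplane in its proof is a standard device for anti-blocking bodies; see, for
example, \cite{CKLMS}.

\begin{prop}\label{prop:comparison}
For every basis $B$, we have $\gamma(B)\leq\dfrac{r^{r}}{r!}\,\pi(B)$.
\end{prop}

\begin{proof}
For $t\in\R^{B}_{\geq0}$, define
\[
  m_{j}(t):=\max_{b\in B}a_{j,b}\,t_{b}
  \qquad\text{and}\qquad
  \ell(t):=\sum_{j\in[n]}m_{j}(t).
\]
Note that $m_{b}(t)=t_{b}$ for $b\in B$. If $(x_{b})_{b\in B}=t$, then by Lemma
\ref{lem:optimal} the basis $B$ is optimal exactly when $x_{j}\geq m_{j}(t)$ for
all $j\notin B$. Integrating over these coordinates gives
\begin{equation}\label{eq:gammaIntegral}
  \gamma(B)=\int_{\R^{B}_{\geq0}}e^{-\ell(t)}\,dt.
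\end{equation}
For each basis $B'$, Lemma \ref{lem:matching} shows that
\[
  \prod_{j\in B'}m_{j}(t)\geq\prod_{b\in B}a_{\alpha(b),b}\,t_{b}
  \geq\frac{w(B')}{w(B)}\,t^{B}.
\]
The product on the left occurs $r!$ times in the expansion of $\ell(t)^{r}$.
Summing over $B'$, we find
\begin{equation}\label{eq:hyperbola}
  t^{B}\leq\frac{\ell(t)^{r}}{r!}\,\pi(B).
\end{equation}

The function $\ell$ is convex and positively homogeneous, and
$\ell(t)\geq\sum_{b}t_{b}$. Hence the set
$\{t\in\R^{B}_{\geq0}:\ell(t)\leq r\}$ is convex and compact. Let $z$ maximize
$t^{B}$ on this set. All coordinates of $z$ are positive. If $\ell(t)=r$, then
the derivative of the logarithm of this product at $z$ in the direction $t-z$ is
not positive, which says that $\sum_{b}t_{b}/z_{b}\leq r$. By homogeneity,
$\ell(t)\geq\sum_{b}t_{b}/z_{b}$ for all $t\in\R^{B}_{\geq0}$. Now
\eqref{eq:gammaIntegral} gives $\gamma(B)\leq z^{B}$, and \eqref{eq:hyperbola}
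gives $z^{B}\leq\pi(B)\,r^{r}/r!$.
\end{proof}

\subsection{The defect of a basis}
We measure how far a basis is from being optimal as follows.

\begin{definition}
For a basis $B$, an element $b\in B$, and $x\in\R^{n}_{>0}$, let
\[
  s_{b}(x):=\min\{x_{j}/a_{j,b}:j\in[n]\text{ and }a_{j,b}>0\}.
\]
The \textbf{defect} of $B$ at $x$ is
\[
  \df_{B}(x):=\sum_{b\in B}\Bigl(\frac{x_{b}}{s_{b}(x)}-1\Bigr).
\]
\end{definition}

Taking $j=b$ shows that $s_{b}(x)\leq x_{b}$, and by Lemma \ref{lem:optimal}
equality holds for every $b$ exactly when $B$ is optimal at $x$. Since
$x_{b}/s_{b}(x)=\max_{j}a_{j,b}x_{b}/x_{j}$, the defect is Lipschitz on every
compact convex subset of $\R^{n}_{>0}$.

\begin{lem}\label{lem:defectGlobal}
For every basis $B$, we have $\int e^{-\df_{B}}\,d\mu\leq2^{r}\gamma(B)$.
\end{lem}

\begin{proof}
Fix the coordinates $x_{j}$ with $j\notin B$. Let $u_{b}\in(0,\infty]$ be the
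minimum of $x_{j}/a_{j,b}$ over those $j\notin B$ with $a_{j,b}>0$, so that
$s_{b}(x)=\min(x_{b},u_{b})$. The conditional probability that $B$ is optimal is
$\prod_{b}(1-e^{-u_{b}})$. The conditional expectation of $e^{-\df_{B}}$ also
factors over $b\in B$. The factor for $b$ is $1$ if $u_{b}=\infty$, and
otherwise it is
\[
  (1-e^{-u_{b}})+\int_{u_{b}}^{\infty}e^{-(t/u_{b}-1)}e^{-t}\,dt
  =(1-e^{-u_{b}})+\frac{u_{b}e^{-u_{b}}}{1+u_{b}}.
\]
Because $ue^{-u}\leq1-e^{-u}$, this is at most $2(1-e^{-u_{b}})$. The statement
follows by integrating over the fixed coordinates.
\end{proof}

The defect may depend on all $n$ coordinates. Nevertheless, positivity of the
costs gives the following estimate, in which $n$ does not appear.

\begin{lem}\label{lem:defectLocal}
Let $P\subseteq\R^{n}_{>0}$ be a convex body, and let $B$ be optimal at
$c=c(P)$. Then,
\[
  \int\df_{B}\bigl(\tfrac23c+\tfrac13x\bigr)\,d\mu_{P}(x)\leq\frac r2.
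\]
\end{lem}

\begin{proof}
Write $x'=\frac23c+\frac13x$. Each coordinate of $x'$ is at least the
corresponding coordinate of $\frac23c$, so
$s_{b}(x')\geq\frac23s_{b}(c)=\frac23c_{b}$. The mean of $x'_{b}$ is $c_{b}$.
Therefore, the mean of $x'_{b}/s_{b}(x')-1$ is at most $\frac12$ for each
$b\in B$.
\end{proof}

\section{Mapping costs to the independence complex via margins}\label{section:margins}

In this section we construct the map \eqref{eq:introMap}. The optimal basis
jumps as the costs vary, so we weight each of its elements by the loss incurred
on giving that element up.

\begin{definition}
For $x\in\R^{n}_{>0}$, let $V(x)$ be the maximum of $w(B)/x^{B}$ over all bases.
Let $V_{i}(x)$ be the maximum over the bases which do not contain $i$, with
$V_{i}(x)=0$ if there are none. The \textbf{margin} of $i\in[n]$ is
$\rho_{i}(x):=V(x)-V_{i}(x)$.
\end{definition}

The margins are continuous and non-negative, and $\rho_{i}(x)>0$ if and only if
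$i$ belongs to every basis which is optimal at $x$.

\begin{lem}\label{lem:codimension}
The set of $x\in\R^{n}_{>0}$ at which all margins vanish is contained in a
finite union of linear subspaces of codimension $r$.
\end{lem}

\begin{proof}
Suppose that all margins vanish at $x$, and let $B$ be optimal at $x$. For each
$b\in B$, some optimal basis $B'$ does not contain $b$. Choose
$j=j(b)\in B'\setminus B$ as in \eqref{eq:exchange}. Dividing that inequality by
$x^{B}x^{B'}$ gives
\[
  V(x)^{2}\leq\frac{w(B-b+j)}{x^{B-b+j}}\cdot\frac{w(B'-j+b)}{x^{B'-j+b}}.
\]
Both factors are at most $V(x)$, so $B-b+j$ is also optimal. Thus,
$a_{j(b),b}>0$ and
\[
  x_{b}=x_{j(b)}/a_{j(b),b}\qquad\text{for every }b\in B.
\]
These $r$ equations express the coordinates in $B$ in terms of the coordinates
outside $B$, so they are linearly independent. There are finitely many choices
of $B$ and of the function $j$.
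\end{proof}

\begin{example}
For $U_{r,n}$ with $n>r$ and $w\equiv1$, all margins vanish exactly when the
smallest coordinate of $x$ occurs at least $r+1$ times. More generally, suppose
that $M$ has no coloops. In logarithmic coordinates, and up to sign, the common
zero set of the margins is the tropical linear space of the dual valuated
matroid \cite{speyer}. For $w\equiv1$ it is the support of the Bergman fan of
the dual matroid. We will only use its codimension.
\end{example}

Fix a non-empty finite union $T\subseteq\R^{n}$ of linear subspaces of
codimension $r$ which contains the set in Lemma \ref{lem:codimension}.

\begin{prop}\label{prop:map}
There is a continuous map $g\colon\R^{n}_{>0}\setminus T\to|\IN(M)|$ such that
$g(x)\in|B|$ whenever $B$ is optimal at $x$.
\end{prop}

\begin{proof}
Take $g(x)=(\rho_{1}(x),\dots,\rho_{n}(x))/\sum_{i}\rho_{i}(x)$. The denominator
is positive away from $T$, and the support of the numerator lies in every
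optimal basis.
\end{proof}

The codimension of $T$ enters the proof through the next estimate.

\begin{lem}\label{lem:tube}
For every convex body $K\subseteq\R^{n}_{>0}$, there is a constant $C$ such that
\[
  \int_{K}e^{-\dist(x,T)/\tau}\,d\mu(x)\leq C\tau^{r}\qquad\text{for all }\tau>0.
\]
\end{lem}

\begin{proof}
The integrand is at most the sum of $e^{-\dist(x,W)/\tau}$ over the subspaces
$W$ which make up $T$, and the density of $\mu$ is at most $1$. By Fubini's
theorem, the term for $W$ contributes at most $\tau^{r}\int_{\R^{r}}e^{-\|u\|}\,du$
times the $(n-r)$-dimensional volume of the orthogonal projection of $K$ to $W$.
\end{proof}

\section{Lower bounds for the topological overlap of a matroid}\label{section:lower}

In this section we prove Theorem \ref{thm:main}. We first prove an overlap
theorem for the measure $\gamma$. The argument follows the scheme of
\cite{gromov03}: one fiber passes through the centers of all pieces of a convex
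partition, and each piece has definite mass near its center. The two statements
that we need are Propositions \ref{prop:barycenters} and \ref{prop:contraction}
of the appendix.

\begin{thm}\label{thm:gamma}
For every continuous $f\colon|\IN(M)|\to\R^{d}$, there is $y\in\R^{d}$ such that
$\gamma(\cB_{f}(y))\geq3\,(6\sqrt e)^{-r}$.
\end{thm}

\begin{proof}
Let $\omega:=\max_{y}\gamma(\cB_{f}(y))$. Fix a convex body
$K\subseteq\R^{n}_{>0}$. Let $D$ be its diameter, let $C$ be as in Lemma
\ref{lem:tube}, and let $L$ be a common Lipschitz constant for the functions
$\df_{B}$ on $K$. Fix $\tau\in(0,1)$ and $\delta>0$. Define
$F\colon K\to\R^{d}$ by
\[
  F(x):=\begin{cases}
    \min\{1,\dist(x,T)/\tau\}\cdot f(g(x)) & x\notin T,\\
    0 & x\in T.
  \end{cases}
\]
This map is continuous because $f$ is bounded. Proposition
\ref{prop:barycenters} provides a point $y\in\R^{d}$ and finitely many convex
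bodies $P\subseteq K$ with disjoint interiors. Each of them is a
$(d,\delta)$-pancake with $F(c(P))=y$, and their total measure is at least
$\mu(K)-\delta$. Call $P$ \textit{near} if $\dist(c(P),T)<\tau$, and call it
\textit{far} otherwise.

Suppose that $P$ is near. For $x\in P$, the point $(1-\tau)c(P)+\tau x$ lies
within distance $\tau(1+D)$ of $T$. We apply Proposition \ref{prop:contraction}
with $\varepsilon=\tau$ to the function $\psi=-\dist(\,\cdot\,,T)/\tau$, whose
Lipschitz constant is at most $1/\tau$. This gives
\[
  \int_{P}e^{-\dist(x,T)/\tau}\,d\mu(x)\geq\mu(P)\,\tau^{d}e^{-1-D-2\delta/\tau}.
\]
We sum over the near pieces and use Lemma \ref{lem:tube}. Since $r-d=1$,
\begin{equation}\label{eq:near}
  \sum_{P\text{ near}}\mu(P)\leq C\tau\,e^{1+D+2\delta/\tau}.
\end{equation}

Suppose now that $P$ is far, and choose a basis $B$ which is optimal at $c(P)$.
Then, $y=F(c(P))=f(g(c(P)))$, so $B\in\cB_{f}(y)$ by Proposition \ref{prop:map}.
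We apply Proposition \ref{prop:contraction} with $\varepsilon=\frac13$ to
$\psi=-\df_{B}$. By Lemma \ref{lem:defectLocal},
\[
  \int_{P}e^{-\df_{B}}\,d\mu\geq\mu(P)\,3^{-d}e^{-r/2-2L\delta}.
\]
We sum over the far pieces, grouping them according to the chosen basis. The
pieces have disjoint interiors, so Lemma \ref{lem:defectGlobal} gives
\begin{equation}\label{eq:far}
  \sum_{P\text{ far}}\mu(P)
  \leq3^{d}e^{r/2+2L\delta}\sum_{B\in\cB_{f}(y)}\int e^{-\df_{B}}\,d\mu
  \leq3^{d}\,2^{r}e^{r/2+2L\delta}\,\omega.
\end{equation}

Adding \eqref{eq:near} and \eqref{eq:far}, we obtain
\[
  \mu(K)-\delta\leq C\tau\,e^{1+D+2\delta/\tau}
  +3^{d}\,2^{r}e^{r/2+2L\delta}\,\omega.
\]
The constants $C$, $D$, and $L$ do not depend on $\delta$ or $\tau$. Letting
first $\delta\to0$ and then $\tau\to0$ leaves
$\mu(K)\leq3^{d}\,2^{r}e^{r/2}\,\omega=\frac13(6\sqrt e)^{r}\omega$. Finally, we
may choose $K$ with $\mu(K)$ arbitrarily close to $1$.
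\end{proof}

Our main theorem now follows from the comparison of the two measures.

\begin{thm}\label{thm:main}
Let $M$ be a matroid of rank $r\geq2$, and let $w$ be a valuation on $M$. Then,
\[
  \ov(M,w)\;\geq\;\frac{3}{(6\sqrt e)^{r}}\cdot\frac{r!}{r^{r}}\;>\;27^{-r}.
\]
\end{thm}

\begin{proof}
By Proposition \ref{prop:comparison},
$\pi(\cB_{f}(y))\geq\gamma(\cB_{f}(y))\,r!/r^{r}$ for all $f$ and $y$, so the
first inequality follows from Theorem \ref{thm:gamma}. The second holds because
$r!/r^{r}\geq e^{-r}$ and $6e^{3/2}<27$.
\end{proof}

\begin{cor}\label{cor:twoSided}
Let $M$ be a matroid of rank $r\geq2$, and let $w$ be a valuation on $M$. Then,
\[
  10^{-r}\cdot\frac{r!}{r^{r}}\;\leq\;\ov\bigl(M^{(m)},w^{(m)}\bigr)\;\leq\;
  \frac{r!}{r^{r}}+O_{r}(1/m).
\]
In particular, the infimum of the overlaps of all matroids of rank $r$ is
$e^{-\Theta(r)}$.
\end{cor}

\begin{proof}
Since $6\sqrt e<10$, the lower bound follows from Theorem \ref{thm:main} applied
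to $(M^{(m)},w^{(m)})$. The upper bound is Proposition \ref{prop:parallel}.
\end{proof}

For the affine maps of Example \ref{ex:affine}, we obtain a selection lemma with
an arbitrary matroid constraint.

\begin{cor}
Let $p_{1},\dots,p_{n}\in\R^{d}$ with $d\geq1$, and let $M$ be a matroid of rank
$d+1$ on $[n]$. Then, some point lies in $\conv\{p_{b}:b\in B\}$ for at least a
$27^{-(d+1)}$ fraction of the bases $B$ of $M$.
\end{cor}

\begin{rmk}
We do not know whether $\ov(M,w)\geq r!/r^{r}$ holds for every valuated matroid.
Proposition \ref{prop:parallel} shows that no larger constant is possible.
\end{rmk}

\section{Topological overlap for lattices of flats}\label{section:flags}

In this section $M$ has rank $r+1$, and we keep the notation $d=r-1$. Let
$\Delta(M)$ be the order complex of the lattice of flats of $M$ with its least
and greatest elements removed. Its facets are the flags
$F_{1}\subsetneq\dots\subsetneq F_{r}$ in which $F_{k}$ has rank $k$, so it has
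dimension $d$.

\begin{definition}
Choose a uniformly random independent set of size $r$ and a uniformly random
ordering $(i_{1},\dots,i_{r})$ of it. Let $\beta$ be the distribution of the
flag with $F_{k}=\cl(i_{1},\dots,i_{k})$. We define $\ov(\Delta(M))$ to be the
minimum, over all continuous $f\colon|\Delta(M)|\to\R^{d}$, of the largest
$\beta$-measure of a set of facets whose images have a common point.
\end{definition}

\begin{example}
If $M$ is a projective geometry over a finite field, then $\Delta(M)$ is a
spherical building of type $A_{r}$, and $\beta$ is the uniform measure on its
chambers.
\end{example}

\begin{thm}\label{thm:flags}
Let $M$ be a matroid of rank $r+1\geq3$. Then, $\ov(\Delta(M))\geq 27^{-r}/r!$.
On the other hand, $\ov(\Delta(U_{r+1,m}))\leq 1/r!+O_{r}(1/m)$.
\end{thm}

\begin{proof}
Let $M'$ be the truncation of $M$ to rank $r$. Taking closures in $M$ defines a
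simplicial map from the barycentric subdivision of $\IN(M')$ to $\Delta(M)$. It
sends the simplex of a basis $B$ of $M'$ onto the union of the $r!$ facets
generated by the orderings of $B$. Given $f\colon|\Delta(M)|\to\R^{d}$, apply
Theorem \ref{thm:main} to the composite. We obtain a point $y$ such that, for at
least a $27^{-r}$ fraction of the bases of $M'$, at least one ordering generates
a facet whose image contains $y$. This proves the lower bound.

The complex $\Delta(U_{r+1,m})$ is the barycentric subdivision of
$\IN(U_{r,m})$, and $\beta$ is uniform. Map it to $\R^{d}$ by the affine map
defined by points $p_{1},\dots,p_{m}$ whose coordinates are algebraically
independent over $\mathbb Q$. For an $r$-element set $B$, call a hyperplane a
\textit{wall} of $B$ if it is the locus where two given barycentric coordinates
with respect to $(p_{b})_{b\in B}$ agree. A point on no wall of $B$ lies in the
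image of at most one of the $r!$ facets which subdivide $|B|$.

Take $d+1$ pairwise disjoint sets $B$ and one wall of each. These walls have no
common point. Indeed, a common point would force the determinant of their
equations to vanish. This determinant is a polynomial with rational coefficients
in the coordinates of the $p_{i}$, and it is not the zero polynomial, because
the walls can be moved independently to arbitrary hyperplanes. Now fix
$y\in\R^{d}$. A maximal disjoint family of sets $B$ having a wall through $y$
has at most $d$ members, so every such set meets one fixed set of at most $dr$
elements. The fraction of sets $B$ with a wall through $y$ is therefore at most
$dr^{2}/m$, and $y$ is covered by at most a $1/r!+dr^{2}/m$ fraction of the
facets.
\end{proof}

\appendix

\section{Log-concave measures on pancakes}\label{section:pancakes}

In this appendix we prove the two statements about convex partitions which were
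used in Theorem \ref{thm:gamma}. Both are variants of steps in the localization
method of \cite{gromov03,klartag}, with the barycenter as the center of each
piece. We assume that $1\leq d\leq n-1$.

\begin{prop}\label{prop:barycenters}
Let $K\subseteq\R^{n}_{>0}$ be a convex body, let $F\colon K\to\R^{d}$ be
continuous, and let $\delta>0$. There exist $y\in\R^{d}$ and a finite family of
convex bodies $P\subseteq K$ with disjoint interiors such that
\begin{enumerate}
\item each $P$ is a $(d,\delta)$-pancake with $F(c(P))=y$, and
\item $\sum_{P}\mu(P)\geq\mu(K)-\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $N$ and $\mathcal K$ from Theorem \ref{thm:partition} for a ball
$\Omega\supseteq K$, and let $\theta:=2^{-N}\delta$. For $Q\in\mathcal K$, define
\[
  I(Q):=\min\{1,\mu(Q\cap K)/\theta\}\cdot F(c(Q\cap K)),
\]
with $I(Q)=0$ if $\mu(Q\cap K)=0$. When the parameters $(u_{1},\dots,u_{N})$
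converge, the indicator functions of the corresponding sets converge almost
everywhere. Hence $\mu(Q\cap K)$ and $\int_{Q\cap K}x\,d\mu$ are continuous on
$\mathcal K$. As $F$ is bounded, $I$ is continuous.

Let $Q_{1},\dots,Q_{2^{N}}$ be a partition on which $I$ takes a common value
$y$, and keep the sets $P=Q_{i}\cap K$ of measure at least $\theta$. They have
non-empty interior, so they are $(d,\delta)$-pancakes, and they satisfy
$F(c(P))=I(Q_{i})=y$. The discarded sets have total measure at most
$2^{N}\theta=\delta$.
\end{proof}

The second statement says that contracting a pancake towards its barycenter by a
factor $\varepsilon$ costs $\varepsilon^{d}$ rather than $\varepsilon^{n}$.

\begin{prop}\label{prop:contraction}
Let $P\subseteq\R^{n}_{>0}$ be a convex body which is a $(d,\delta)$-pancake,
let $\psi\colon P\to\R$ be $L$-Lipschitz, and let $0<\varepsilon<1$. Then,
\[
  \int e^{\psi}\,d\mu_{P}\geq\varepsilon^{d}
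  \exp\Bigl(\int\psi\bigl((1-\varepsilon)c(P)+\varepsilon x\bigr)\,d\mu_{P}(x)
  -2L\delta\Bigr).
\]
\end{prop}

\begin{proof}
Let $E$ be a $d$-dimensional affine subspace such that $P$ lies within distance
$\delta$ of $E$, and let $q$ be the orthogonal projection onto $E$. Write
$\nu:=q_{*}\mu_{P}$. By Pr\'ekopa's theorem that marginals of log-concave
densities are log-concave \cite{prekopa}, $\nu$ has a log-concave density
$\varphi$ on $E$. This density is bounded, vanishes outside $q(P)$, and is
positive on the relative interior of $q(P)$. In particular, $\log\varphi$ is
$\nu$-integrable. The barycenter of $\nu$ is $\bar c:=q(c(P))$, and the
homothety $h(u):=(1-\varepsilon)\bar c+\varepsilon u$ maps $q(P)$ into itself.

For $u\in q(P)$, let $\bar\psi(u)$ be the minimum of $\psi$ on
$P\cap q^{-1}(u)$. This function is bounded and lower semicontinuous. Each set
$P\cap q^{-1}(u)$ has diameter at most $2\delta$, so
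\begin{equation}\label{eq:fiberwise}
  \psi(x)-2L\delta\leq\bar\psi(q(x))\leq\psi(x)\qquad\text{for }x\in P.
\end{equation}
We use the second of these inequalities, restrict the integral to $h(q(P))$,
change variables, and apply Jensen's inequality:
\begin{align*}
  \int e^{\psi}\,d\mu_{P}
  &\geq\int_{h(q(P))}e^{\bar\psi(v)}\varphi(v)\,dv
  =\varepsilon^{d}\int e^{\bar\psi(h(u))}\,\frac{\varphi(h(u))}{\varphi(u)}\,d\nu(u)\\
  &\geq\varepsilon^{d}\exp\Bigl(\int\bar\psi(h(u))\,d\nu(u)
  +\int\log\frac{\varphi(h(u))}{\varphi(u)}\,d\nu(u)\Bigr).
\end{align*}
Because $\log\varphi$ is concave,
\[
  \int\log\frac{\varphi(h(u))}{\varphi(u)}\,d\nu(u)
  \geq(1-\varepsilon)\Bigl(\log\varphi(\bar c)-\int\log\varphi\,d\nu\Bigr)\geq0,
\]
where the last step is Jensen's inequality at the barycenter $\bar c$. Finally,
$h(q(x))=q((1-\varepsilon)c(P)+\varepsilon x)$, so the first inequality in
\eqref{eq:fiberwise} gives
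\[
  \int\bar\psi(h(u))\,d\nu(u)
  \geq\int\psi\bigl((1-\varepsilon)c(P)+\varepsilon x\bigr)\,d\mu_{P}(x)-2L\delta.
  \qedhere
\]
\end{proof}

\begin{thebibliography}{99}

\bibitem{tverberg}
\textit{Asymptotically sharp bounds for the number of Tverberg partitions},
preprint (2026), arXiv:2612.22686.

\bibitem{barany}
I.~B\'ar\'any, \textit{A generalization of Carath\'eodory's theorem}, Discrete
Math. \textbf{40} (1982), 141--152.

\bibitem{BF}
E.~Boros and Z.~F\"uredi, \textit{The number of triangles covering the center of
an $n$-set}, Geom. Dedicata \textbf{17} (1984), 69--77.

\bibitem{brualdi}
R.~A. Brualdi, \textit{Comments on bases in dependence structures}, Bull.
Austral. Math. Soc. \textbf{1} (1969), 161--167.

\bibitem{BMN}
B.~Bukh, J.~Matou\v{s}ek, and G.~Nivasch, \textit{Stabbing simplices by points
and flats}, Discrete Comput. Geom. \textbf{43} (2010), 321--338.

\bibitem{CKLMS}
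I.~Csisz\'ar, J.~K\"orner, L.~Lov\'asz, K.~Marton, and G.~Simonyi,
\textit{Entropy splitting for antiblocking corners and perfect graphs},
Combinatorica \textbf{10} (1990), 27--40.

\bibitem{DD}
Y.~Dikstein and I.~Dinur, \textit{Coboundary and cosystolic expansion without
dependence on dimension or degree}, arXiv:2304.01608.

\bibitem{DW}
A.~W.~M. Dress and W.~Wenzel, \textit{Valuated matroids}, Adv. Math.
\textbf{93} (1992), 214--250.

\bibitem{gromov03}
M.~Gromov, \textit{Isoperimetry of waists and concentration of maps}, Geom.
Funct. Anal. \textbf{13} (2003), 178--215.

\bibitem{gromov10}
M.~Gromov, \textit{Singularities, expanders and topology of maps. Part 2: From
combinatorics to topology via algebraic isoperimetry}, Geom. Funct. Anal.
\textbf{20} (2010), 416--526.

\bibitem{jiang}
Z.~Jiang, \textit{A slight improvement to the colored B\'ar\'any's theorem},
Electron. J. Combin. \textbf{21} (2014), arXiv:1405.2503.

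\bibitem{karasev}
R.~Karasev, \textit{A simpler proof of the
Boros--F\"uredi--B\'ar\'any--Pach--Gromov theorem}, Discrete Comput. Geom.
\textbf{47} (2012), 492--495.

\bibitem{klartag}
B.~Klartag, \textit{Convex geometry and waist inequalities}, Geom. Funct. Anal.
\textbf{27} (2017), 130--164. Numbering follows arXiv:1608.04121.

\bibitem{LMM}
A.~Lubotzky, R.~Meshulam, and S.~Mozes, \textit{Expansion of building-like
complexes}, Groups Geom. Dyn. \textbf{10} (2016), 155--175.

\bibitem{MW}
J.~Matou\v{s}ek and U.~Wagner, \textit{On Gromov's method of selecting heavily
covered points}, Discrete Comput. Geom. \textbf{52} (2014), 1--33.

\bibitem{murota}
K.~Murota, \textit{Valuated matroid intersection I: Optimality criteria}, SIAM
J. Discrete Math. \textbf{9} (1996), 545--561.

\bibitem{norin}
Norin, 2026, as cited in \cite[\S7]{tverberg}.

\bibitem{oxley}
J.~G. Oxley, \textit{Matroid theory}, Oxford University Press, 1992.

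\bibitem{prekopa}
A.~Pr\'ekopa, \textit{On logarithmic concave measures and functions}, Acta Sci.
Math. (Szeged) \textbf{34} (1973), 335--343.

\bibitem{speyer}
D.~E. Speyer, \textit{Tropical linear spaces}, SIAM J. Discrete Math.
\textbf{22} (2008), 1527--1558.

\end{thebibliography}

\end{document}
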